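\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{example}[thm]{Example}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bK}{\breve{K}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}
\title{The Fontaine--Mazur Conjecture in Weight One, and the Section Conjecture}
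\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this work we ask which homotopy fixed points of a curve over a number field come from rational points. A locally geometric section of the fundamental group of a projective curve of genus at least two determines a collection of Galois representations. If the section comes from a point, these are the Tate modules of the covers branched at that point. We prove that the section comes from a rational point if and only if these representations occur in abelian varieties. It follows that the Fontaine--Mazur conjecture in weight one implies that finite descent cuts out the rational points of every such curve, over every number field. Together with the recently announced $p$-adic section conjecture, it implies Grothendieck's section conjecture over number fields.

The proof rests on a rigidity property: certain abelian varieties over $p$-adic fields are determined by their Tate modules. We construct such abelian varieties, for an arbitrary curve and point, from cyclic covers of large $p$-power degree.
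\end{abstract}

\tableofcontents

\section{Introduction: Motivic Sections}

The relative \'etale homotopy type of Barnea and Schlank \cite{BS} assigns to a variety $X$ over a field $k$ a set $X(hk)$ of homotopy fixed points, together with a map
$$h:X(k)\to X(hk).$$
The main question about this map is how close it is to a bijection. Suppose that $k$ is a number field and $X$ is a smooth projective curve of genus at least two. Then $X(hk)$ is the set of conjugacy classes of sections of $\pi_1(X)\to G_k$ (see \cite{Qui}). The map $h$ is injective, and Grothendieck's \emph{section conjecture} \cite{Gro} predicts that it is bijective.

A section is called \emph{Selmer} if at every place $u$ of $k$ it comes from a point $x_u\in X(k_u)$. A proof that every section is Selmer was recently announced in \cite{OAI}. What remains is the global problem of producing a rational point from a Selmer section. In this paper we reduce that problem, for all curves and all number fields, to a standard conjecture on Galois representations.

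We begin by describing the representations involved. A section allows us to puncture $X$ at a point that is not yet known to exist.

\begin{define}\label{d:virtual_curve}
Let $s$ be a section of $\pi_1(X)\to G_k$. The first projection $(X\times X)\setminus\mathrm{diagonal}\to X$ gives an extension of $\pi_1(X)$ by the fundamental group $\Delta$ of a once-punctured geometric fibre. We denote its pullback along $s$ by
$$1\to\Delta\to\Pi_s\to G_k\to 1.$$
For an open subgroup $\Pi'\subseteq\Pi_s$ with image $G_F\subseteq G_k$, we let $T(\Pi')$ be the quotient of $(\Pi'\cap\Delta)^{\mathrm{ab}}$ by the inertia groups of the punctures. It is a free $\widehat\ZZ$-module with an action of $G_F$.
\end{define}

\begin{define}\label{d:motivic}
A $\widehat\ZZ[G_F]$-module $T$ is called \emph{motivic} if, for some prime $\ell$, every irreducible constituent of $T\otimes\overline\QQ_\ell$ occurs in $V_\ell(B)\otimes\overline\QQ_\ell$ for some abelian variety $B$ over $F$. The section $s$ is called \emph{motivic} if every $T(\Pi')$ is motivic.
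\end{define}

\begin{example}\label{e:point}
Suppose that $s$ comes from $x\in X(k)$. Then $\Pi_s=\pi_1(X\setminus x)$, and $T(\Pi')$ is the Tate module of the Jacobian of a cover of $X$ branched at $x$. Thus $s$ is motivic.
\end{example}

Our main result, proved in Section \ref{s:main}, is the converse.

\begin{thm}\label{t:main}
Let $X$ be a smooth projective geometrically connected curve of genus at least two over a number field. A Selmer section of $X$ comes from a rational point if and only if it is motivic.
\end{thm}

The representations attached to a Selmer section are geometric in the sense of Fontaine and Mazur \cite{FM}. Their conjecture, combined with the Tate, semisimplicity and Hodge conjectures, predicts the following (compare \cite{PVZ}). We normalize the cyclotomic character to have Hodge--Tate weight $1$.

\begin{conj}[Fontaine--Mazur in weight one]\label{c:FM}
Let $F$ be a number field and let $\rho$ be a continuous irreducible representation of $G_F$ over $\overline\QQ_\ell$. Suppose that $\rho$ is de Rham above $\ell$ with Hodge--Tate weights in $\{0,1\}$. Suppose also that at almost all places $u$ it is unramified, with Frobenius eigenvalues that are Weil numbers of absolute value $\sqrt{Nu}$. Then $\rho$ occurs in $V_\ell(B)\otimes\overline\QQ_\ell$ for some abelian variety $B$ over $F$.
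\end{conj}

For a possibly affine curve, we call a section \emph{geometric} if it comes from a rational point or a rational cusp, and \emph{Selmer} if it is geometric at every place.

\begin{thm}[see Section \ref{s:rational}]\label{t:FM}
Assume Conjecture \ref{c:FM}, for one prime $\ell$ and all number fields. Let $X$ be a hyperbolic curve over a number field $k$.
\begin{enumerate}
\item Every Selmer section of $X$ is geometric.
\item If $X$ is projective, then the adelic points of $X$ that survive all finite descent obstructions are exactly the rational points (archimedean components being taken up to connected components). In particular, the homotopy obstruction is the only obstruction to the Hasse principle for $X$.
\item If the $p$-adic section conjecture holds, as announced in \cite{OAI}, then every section of $X$ is geometric.
\end{enumerate}
\end{thm}

\begin{rem}
Theorem \ref{t:main} is unconditional. Theorem \ref{t:FM} is conditional, and we prove no new case of Conjecture \ref{c:FM}. The preprint \cite{OAI} is used only in part (3).
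\end{rem}

The idea of applying modularity or the Fontaine--Mazur conjecture to sections is due to Helm and Voloch \cite{HV}, who treated integral points on twists of modular curves. Patrikis, Voloch and Zarhin \cite{PVZ} extended it, conditionally, to moduli spaces of abelian varieties. Stix \cite{Sti} and Steklov \cite{Ste} studied the Legendre family in this way. Alp\"oge and Lawrence \cite{AL} deduced from the same conjectures an algorithm for finding the rational points of a curve. In another direction, Selmer sections are known to be geometric if the Jacobian has a nonzero quotient with finite Mordell--Weil and Tate--Shafarevich groups \cite{Sto}, or under Kim's conjecture \cite{BKL}. Betts and Stix \cite{BeSt} proved finiteness results for the local points of Selmer sections. To our knowledge, the section conjecture for a general curve has not previously been derived from conjectures on pure motives.

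The difficulty is the following. Given a family of abelian varieties over $X$, Conjecture \ref{c:FM} provides an abelian variety $B$ over a number field which has, at each place $u$, the same Tate module as the fibre at $x_u$. This does not imply that $B$ is a fibre, because Tate's isogeny theorem fails over local fields. However, the failure is measured by the endomorphisms of the special fibre that commute with the Weil group. When these are totally real, we show that $B$ \emph{is} the fibre at $x_u$, so that $x_u$ is algebraic. We call such fibres \emph{rigid}. A precursor is Serre's isogeny theorem for Tate curves \cite{Se1}, and the role of small centralizers is familiar from Lawrence and Venkatesh \cite{LV}.

Most of our work goes into constructing rigid fibres. We use cyclic covers of degree $p^n$ of a tame cover of $X$, at a place above $p$. These are close to the affine covers of \cite{LV}. We choose the tame cover with Raynaud's theta divisor, following \cite{Ray} and \cite{Tam}. The cyclic cover degenerates at the zeros of an associated differential form, as in \cite{CM} and \cite{Lep}, and a transcendence argument lets us tell the contributions of different zeros apart. Finally, Torelli's theorem and Kummer theory show that the algebraic points $x_u$, for a set of places $u$ of density one, map into a single group of finite rank. We conclude by the Mordell--Lang theorem.

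\subsection{Organization of the paper}
Section \ref{s:prelim} collects what we need about sections. In Section \ref{s:rigid} we prove the rigidity statement (Proposition \ref{p:rigid}). Section \ref{s:covers}, which is purely local, contains the construction of rigid abelian varieties (Proposition \ref{p:admissible}). In Section \ref{s:main} we combine the two and prove Theorem \ref{t:main}. In Section \ref{s:rational} we deduce Theorem \ref{t:FM}.

\section{Preliminaries on Sections}\label{s:prelim}

In this section $X$ is as in Theorem \ref{t:main}, defined over $k$, and $s$ is a Selmer section with local points $x_u$. These are unique at the finite places. A \emph{neighbourhood} of $s$ is a finite \'etale cover $X_1\to X$ whose fundamental group contains the image of $s$. The resulting section $s_1$ of $X_1$ is again Selmer. Every open subgroup of $\pi_1(X_{\overline k})$ normalized by $s(G_k)$ determines a neighbourhood.

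The group $\Pi_{s_1}$ is the quotient of an open subgroup of $\Pi_s$ obtained by filling in all punctures but one. Hence $s_1$ is motivic if $s$ is. The same holds for the restriction of $s$ to a finite extension of $k$.

\begin{lem}[Stoll, Stix]\label{l:support}
Let $k'/k$ be finite and let $Z\subseteq X$ be a finite subscheme. If $x_u\in Z$ for all $u$ in a set of places of $k'$ of density one, then $s$ comes from a point of $X(k)$.
\end{lem}
\begin{proof}
The adelic point $(x_u)$ survives all finite descent obstructions \cite[Theorem 11]{HaSt}. By \cite[Theorem 8.2]{Sto}, such a point is rational as soon as it lies in a finite subscheme at a set of places of density one. Applying this over $k'$, we get $x_u\in Z$ for every finite place $u$ of $k$. Applying it over $k$ to each neighbourhood of $s$, we get a compatible system of rational points over $Z$, so $s$ comes from a point (see \cite[Section 3]{Sti}).
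\end{proof}

\begin{define}
Let $F$ be a number field. Let $T$ be a free $\widehat\ZZ$-module of finite rank, with a continuous action of $G_F$ and an equivariant alternating pairing to $\widehat\ZZ(1)$.
\begin{enumerate}
\item A \emph{local model} of $T$ at an embedding $e:\overline F\to\overline\QQ_p$ is a polarized abelian variety $A$ over the completion $F_e$, together with a $G_{F_e}$-equivariant isometry $T\cong T(A)$.
\item We call $T$ a \emph{virtual abelian variety} if it has a local model at every $e$, with good reduction for almost all $p$.
\end{enumerate}
We write $T_\ell$ for the $\ell$-part of $T$, and $V_\ell=T_\ell\otimes\QQ$.
\end{define}

\begin{lem}\label{l:virtual}
With its intersection pairing, each $T(\Pi')$ is a virtual abelian variety.
\end{lem}
\begin{proof}
Over a decomposition group at $u$, the extension $\Pi_s$ is $\pi_1(X_{k_u}\setminus x_u)$. Thus $\Pi'$ defines a cover branched at $x_u$, and its Jacobian is a local model. For almost all $u$, the curve $X$ has good reduction and the Galois closure of the geometric cover has degree prime to $u$. The Jacobian then has potentially good reduction. It has good reduction if, in addition, $u\nmid 3$ and $T(\Pi')/3$ is unramified at $u$ \cite{ST}.
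\end{proof}

\begin{lem}\label{l:forms}
Let $\Pi'\subseteq\Pi_s$ be the preimage, under the second projection, of the fundamental group of a neighbourhood $Y$ of $s_F$. Put $\Delta'=\Pi'\cap\Delta$. Then every $G_F$-invariant class in $H^1(\Delta',\mu_N)$ extends to $\Pi'$, and the extensions form a torsor under $F^\times/F^{\times N}$.
\end{lem}
\begin{proof}
By the Hochschild--Serre sequence, the only obstruction lies in the Brauer group of $F$. At every place, $Y$ has a local point, and so does any dense open subset of $Y$. Hence the obstruction vanishes locally, and therefore globally.
\end{proof}

We call such an extension a \emph{form} of the class over $F$. The zero set of a cocycle representing it is an open subgroup of $\Pi_s$, and so gives a virtual abelian variety. Changing the form by $\beta\in F^\times$ twists the Galois action by the Kummer cocycle of $\beta$, acting through the deck group $\mu_N$.

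\section{Rigid Local Models}\label{s:rigid}

In this section we show that a motivic virtual abelian variety comes from an actual one, which moreover agrees with each of its rigid local models.

Let $A$ and $A'$ be abelian varieties with potentially good reduction over a finite extension $K$ of $\QQ_p$. The Weil group $W$ of $K$ acts on their geometric special fibres $\overline A$ and $\overline A'$ \cite{ST}. We denote by $\Hom_W(\overline A,\overline A')$ the $\QQ$-vector space of equivariant quasi-homomorphisms. We shall use the following facts. They reduce to the case of good reduction by passing to a finite Galois extension and taking invariants.
\begin{enumerate}
\item[(T1)] For $\ell\neq p$, the representation $V_\ell(A)$ of $W$ is semisimple, and $\Hom_W(\overline A,\overline A')\otimes\QQ_\ell=\Hom_W(V_\ell A,V_\ell A')$ \cite{Ta1}.
\item[(T2)] A $G_K$-equivariant map $V_pA\to V_pA'$ extends, up to isogeny, to the $p$-divisible groups \cite{Ta2}. Its reduction is an element of $\Hom_W(\overline A,\overline A')\otimes\QQ_p$ \cite{WM}.
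\item[(T3)] If this reduction lies in $\Hom_W(\overline A,\overline A')$, then the map comes from a quasi-homomorphism $A\to A'$. This is the Serre--Tate theorem \cite{Kat}.
\end{enumerate}

We fix a totally real number field $E$ having a single prime above $p$.

\begin{define}\label{d:rigid}
Let $A$ be an abelian variety over $K$ on which $E$ acts by quasi-endomorphisms. We call $A$ \emph{rigid} if the following conditions hold:
\begin{enumerate}
\item $A$ has potentially good reduction.
\item $\End_W(\overline A)\cong E^r$ for some $r$, with $E$ embedded diagonally.
\item The ring $\cO_E^r$ preserves $T_\ell(A)$ for every $\ell\neq p$.
\end{enumerate}
\end{define}

For the rest of the section, $T$ is a motivic virtual abelian variety over $F$, and $E$ acts on $T\otimes\QQ$ commuting with $G_F$. A \emph{rigid local model} is a local model at an embedding $\overline F\to\overline\QQ_p$ that is rigid for this action of $E$. We assume that one exists, and call it $A$.

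\begin{lem}\label{l:isogeny_class}
There is an abelian variety $B$ over $F$ such that $V_\ell(B)\cong V_\ell$ for all $\ell$, and $\End(B)\otimes\QQ$ is a product of copies of $E$.
\end{lem}
\begin{proof}
Let $B_j$ be a simple abelian variety over $F$. Let $D_j$ be its endomorphism algebra, of dimension $d_j^2$ over its centre $Z_j$. By Faltings \cite{Fal}, $V_\ell(B_j)\otimes\overline\QQ_\ell$ is a sum of distinct irreducible representations indexed by the embeddings of $Z_j$, each with multiplicity $d_j$. Their Frobenius traces are the images of elements of $Z_j$ that do not depend on $\ell$.

The Frobenius traces on $V_\ell$ are rational and independent of $\ell$. By linear independence of characters, conjugate constituents therefore occur in $V_\ell$ with equal multiplicities. Since $T$ is motivic, there are pairwise non-isogenous $B_j$ and integers $m_j\geq1$ such that
$$[V_\ell]=\sum_j \frac{m_j}{d_j}\,[V_\ell(B_j)]$$
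in the Grothendieck group, for one and hence for every $\ell$.

Take $\ell\neq p$. By (T1) and rigidity, $V_\ell\otimes\overline\QQ_\ell$ is multiplicity free as a representation of $W$, so $m_j=1$. Up to equivariant isogeny, $\overline A$ is a product of $r$ distinct simple factors, each with endomorphism algebra $E$. The variety $B_j$ has potentially good reduction at this place, and $\overline B_j$ is isogenous to the $d_j$-th power of a product of some of these factors. Hence $D_j$ embeds in $M_{d_j}(E)$. On the other hand, $E\otimes\QQ_\ell$ acts faithfully on the summand of $V_\ell^{\mathrm{ss}}$ belonging to $B_j$, and the commutant of $G_F$ on this summand has dimension $[Z_j:\QQ]$. So $[Z_j:\QQ]\geq[E:\QQ]$. Comparing dimensions gives $D_j\cong M_{d_j}(E)$, that is, $d_j=1$ and $D_j\cong E$.

Put $B=\prod B_j$. For every $\ell$, the constituents of $V_\ell$ are those of $V_\ell(B)$. They are distinct, and each is isomorphic to its Tate-twisted dual because $E$ is totally real. An isotropic irreducible subrepresentation of $V_\ell$ would occur twice. So every irreducible subrepresentation is nondegenerate and splits off, and $V_\ell$ is semisimple.
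\end{proof}

\begin{prop}\label{p:rigid}
There are a polarized abelian variety $B$ over $F$ and an equivariant isometry $\alpha:T(B)\to T$ with the following property. For every rigid local model $A'$, at an embedding $e$, there is an isomorphism of polarized abelian varieties $B_{F_e}\cong A'$ that induces $\alpha$ on $p$-adic Tate modules.
\end{prop}
\begin{proof}
Take $B$ as in Lemma \ref{l:isogeny_class}. Choose a polarization $\lambda_B$ and isomorphisms $\alpha_\ell:V_\ell(B)\to V_\ell$. By Faltings,
$$\langle\alpha_\ell x,\alpha_\ell y\rangle=\langle a_\ell x,y\rangle_B$$
for some $a_\ell\in\End(B)\otimes\QQ_\ell$. By (T1) there is an equivariant quasi-isogeny $f:\overline A\to\overline B$. It embeds $\End(B)\otimes\QQ$ in $E^r$. The image contains the diagonal, as one checks after tensoring with $\QQ_\ell$. So it consists of the tuples that are constant on the blocks of some partition of $\{1,\dots,r\}$.

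We have $f^*\lambda_B=\lambda_A\circ b$ with $b\in E^r$ totally positive. By (T1) and (T2), the composite $\gamma_\ell=\alpha_\ell\circ f$ lies in $E^r\otimes\QQ_\ell$ for every $\ell$, including $p$. The Rosati involution is trivial on $E^r$, so
\begin{equation}\label{e:square}
\gamma_\ell^2=a_\ell\, b.
\end{equation}
Rescale $\lambda_B$ by a totally positive element of $\End(B)\otimes\QQ$ so that one coordinate of $b$ in each block equals $1$. Then (\ref{e:square}) shows that $a_\ell$ is a square in $\End(B)\otimes\QQ_\ell$. After modifying the $\alpha_\ell$, we may thus assume that they are isometries. We make no further change to $\lambda_B$ or to the $\alpha_\ell$.

Now let $A'$ be any rigid local model, and define $f$, $b$ and $\gamma_\ell$ for $A'$. Equation (\ref{e:square}) reads $\gamma_\ell^2=b$. An element of $E$ that is a square at every finite place is a square, so we can modify $f$ to get $b=1$. Then $\gamma_\ell^2=1$ for all $\ell$. Since $E\otimes\QQ_p$ is a field, $\gamma_p$ is a tuple of signs, and so lies in $E^r$. Modifying $f$ once more, we get $\gamma_p=1$. By (T3), $f$ lifts to a quasi-isogeny $A'\to B_{F_e}$. It preserves the polarizations and induces $\alpha_p^{-1}$.

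For $\ell\neq p$, the element $\gamma_\ell$ is a unit of $\cO_E^r\otimes\ZZ_\ell$, so it preserves $T_\ell$. Hence $f$ maps $T(A')$ onto $\prod_\ell\alpha_\ell^{-1}(T_\ell)$. This is a $G_F$-stable lattice that does not depend on $A'$. We replace $B$ by the isogenous abelian variety having it as Tate module. Then each $f$ becomes an isomorphism.
\end{proof}

\section{Cyclic Covers of $p$-adic Curves}\label{s:covers}

In this section we construct rigid abelian varieties. Let $K$ be a finite unramified extension of $\QQ_p$. Let $X$ be a smooth projective curve of genus $g\geq2$ over $K$ with good reduction, and let $x\in X(K)$. We assume throughout that $p$ is larger than a constant depending only on $g$. A bar over a curve, a point or a form denotes its reduction to $\overline\FF_p$.

We write $\bK$ for the completed maximal unramified extension of $K$, and $\varphi$ for its Frobenius over $K$. We fix an element $\sigma$ of the inertia group of $K$ that generates a pro-$2$ group and inverts all $p$-power roots of unity. It exists because $K$ is unramified. Note that $\sigma$ acts on any $p$-adic representation through a finite $2$-group.

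\subsection{An ordinary character}

If $\cL^{p-1}$ is trivial, the Cartier operator acts on $H^0(\overline X,\Omega\otimes\cL)$, which is an eigenspace of forms on the associated cyclic cover.

\begin{lem}\label{l:raynaud}
Let $\cL_2$ be a line bundle of order two on $\overline X$. There is a line bundle $\cL$ with $\cL^{(p-1)/2}\cong\cL_2$ such that:
\begin{enumerate}
\item The Cartier operator is bijective on $H^0(\overline X,\Omega\otimes\cL)$.
\item The bundle $\Omega(\overline x)\otimes\cL$ has no base points, and $\overline x$ is not a base point of $\Omega\otimes\cL$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathcal B$ be the cokernel of $\cO\to\mathrm{Fr}_*\cO$. By \cite[Th\'eor\`eme 4.1.1]{Ray}, the line bundles $\mathcal M$ of degree zero with $H^0(\mathcal B\otimes\mathcal M)\neq0$ form a divisor algebraically equivalent to $(p-1)\Theta$. By Serre duality, a bundle $\cL$ violating (1) is, up to inversion and Frobenius twist, a point of this divisor. By Riemann--Roch, a bundle violating (2) has the form $\cO(\pm(\overline x-z))$. Such bundles lie on two divisors algebraically equivalent to $\Theta$.

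For $N$ prime to $p$, an effective divisor algebraically equivalent to $a\Theta$ contains at most $a\,3^{g-1}g!\,N^{2g-2}$ points killed by $N$ (see \cite[Section 4.3]{Ray} and \cite[Section 3]{Tam}). Taking $N=p-1$, we exclude $O_g(p^{2g-1})$ of the $((p-1)/2)^{2g}$ candidates.
\end{proof}

We fix such an $\cL$. Let $Y\to X$ be the lift of the connected cyclic \'etale cover that it defines. Let $\Gamma$ be the Galois group and $D\subseteq Y$ the fibre over $x$. After an unramified extension of $K$, the cover, the group $\Gamma$ and the points of $D$ are defined over $K$, and $Y$ has good reduction. There is a faithful character $\chi:\Gamma\to\ZZ_p^\times$ such that the eigenspace $H^0(Y,\Omega(D))_\chi$ reduces to $H^0(\overline X,\Omega(\overline x)\otimes\cL)$.

\subsection{The differential of a cover}

Put $\Xi=H^1((Y\setminus D)_{\overline K},\ZZ_p(1))$. Taking residues gives an exact sequence
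$$0\to T_p(\Jac Y)\to\Xi\to\ZZ_p[D]^{\deg=0}\to0.$$
If $\xi\in\Xi$ has unit residues, then $\xi\bmod p^n$ defines a $\mu_{p^n}$-cover $C_n(\xi)\to Y$, totally ramified over $D$. We let $A_n(\xi)$ be the Prym variety of $C_n(\xi)\to C_{n-1}(\xi)$, with the polarization induced from the Jacobian. It carries an action of $\ZZ[\zeta]$, where $\zeta$ is a primitive $p^n$-th root of unity.

Let $\cG$ be the $p$-divisible group of the generalized Jacobian of the smooth model of $(Y,D)$. By Cartier duality, an element $\xi\in\Xi$ is a homomorphism $\cG\to\mu_{p^\infty}$ over $\cO_{\CC_p}$. It induces a character $h_\xi$ of the formal group. The form $d\log h_\xi$ defines an element
$$\omega_\xi\in H^0(Y,\Omega(D))\otimes\CC_p,$$
which is integral, is linear in $\xi$, and has the same residues as $\xi$.

Consider a residue disc not meeting $D$, and a point $z$ in it. The Abel--Jacobi map based at $z$ sends the disc into the formal group. The cover $C_n(\xi)$ is obtained from multiplication by $p^n$ on the generalized Jacobian, by pushing out along $\xi$. Hence over the disc it is given by
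\begin{equation}\label{e:kummer}
w^{p^n}=h_\xi,\qquad h_\xi=\exp\int_z\omega_\xi\in1+t\,\cO_{\CC_p}[[t]],
\end{equation}
where $t$ is a parameter on the disc that vanishes at $z$.

Let $M$ be an algebraic extension of $\bK(\mu_{p^\infty})$ such that $G_M$ acts trivially on $\Xi$, and let $\widehat M$ be its completion. Let $z$ and $z'$ be $\widehat M$-points of $Y\setminus D$. For any descent to $M$ of the torsor $\xi\bmod p^n$, the group $G_M$ acts on the fibres over $z$ and $z'$ through two characters. Their difference does not depend on the descent. In the limit we get a homomorphism
$$\theta_\xi(z,z'):G_M\to\ZZ_p(1).$$
If $z'$ lies in the residue disc of $z$, then (\ref{e:kummer}) shows that $\theta_\xi(z',z)$ is the Kummer character $\Kum(h_\xi(z'))$.

\begin{lem}\label{l:tails}
Suppose that $\xi$ has unit residues and that $\overline\omega_\xi$ has only simple zeros. Then $A_n(\xi)$ has potentially good reduction. Up to an isogeny of $p$-power degree,
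$$\overline{A_n(\xi)}=\prod_z\overline A_z,$$
where $z$ runs over the zeros of $\omega_\xi$. Each $\overline A_z$ is stable under $\ZZ[\zeta]$ and has dimension $\frac12[\QQ(\zeta):\QQ]$.

Consider a form of the cover over a finite extension $K'\subseteq M$ of $K$. The Weil group of $K'$ permutes the $\overline A_z$ as it permutes the points $\overline z$. An element $\tau\in G_M$ acts on $\overline A_z$ as $\pm\kappa_z(\tau)$, where $\kappa_z:G_M\to\mu_{p^n}$ is the character of the fibre over $z$.
\end{lem}
\begin{proof}
The zeros $z$ and the series $h_\xi$ are defined over $\widehat M$. Since $\overline z$ is a simple zero, we have $h_\xi=1+at^2+\cdots$ with $a$ a unit. Over the residue disc, the given form of the cover is $w^{p^n}=b\,h_\xi$ for some $b\in\widehat M^\times$, and $\kappa_z=\Kum(b)$.

Put $\pi=\zeta^{p^{n-1}}-1$. Choose $\rho$ with $a\rho^2=p^{n-1}\pi^p$, and write $t=\rho U$. On the disc $|U|\leq1$, the function $h_\xi$ has a $p^{n-1}$-th root of the form $1+\pi^p(U^2+\varepsilon)$ with $|\varepsilon|<1$. The equation $(1+\pi V)^p=1+\pi^p(U^2+\varepsilon)$ reduces to
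$$V^p-V=U^2.$$
So the preimage of this disc consists of $p^{n-1}$ affinoids with smooth reduction of genus $(p-1)/2$. They give components of the stable reduction of $C_n(\xi)$ \cite{BL}. Let $\overline A_z$ be the product of their Jacobians.

The subgroup $\mu_p$ acts on each of these components with rational quotient, so $\overline A_z$ contributes only to the reduction of $A_n(\xi)$. There are $2g(Y)-2+|D|$ zeros, and the Riemann--Hurwitz formula gives
$$\dim A_n(\xi)=\tfrac12(p-1)p^{n-1}\bigl(2g(Y)-2+|D|\bigr)=\sum_z\dim\overline A_z.$$
Thus the $\overline A_z$ account for the whole reduction. The isogeny has $p$-power degree because $A_n(\xi)$ is cut out by an idempotent of $\ZZ[1/p][\mu_p]$. The components defining $\overline A_z$ map to $\overline z$, so the Weil group permutes the factors as claimed.

Finally, the equations above are defined over $\widehat M(b^{1/p^n},\rho)$, and $\tau\rho=\pm\rho$. So $\tau$ acts by the deck transformation $\kappa_z(\tau)$, possibly composed with the hyperelliptic involution $U\mapsto-U$.
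\end{proof}

\subsection{Separating the zeros}

We now look for a class $\xi$ for which the characters $\kappa_z$ are distinct.

Let $\cG_\chi$ be the direct factor of $\cG$ with cotangent space $H^0(Y,\Omega(D))_\chi$. By Lemma \ref{l:raynaud} (1), its connected part is multiplicative. Let $\Lambda^+$ be the character group of this connected part. Via $d\log$, it is a $\ZZ_p$-form of the module of integral forms in $H^0(Y_{\bK},\Omega(D))_\chi$.

The map $\xi\mapsto\omega_\xi$ sends the corresponding summand of $\Xi$ onto $\Lambda^+$. The element $\sigma$ acts by $-1$ on the kernel and trivially on $\Lambda^+$. So each element of $\Lambda^+$ is $\omega_\xi$ for a unique $\sigma$-invariant $\xi$ in this summand.

Let $\Lambda\subseteq\Lambda^+$ consist of the holomorphic forms, and let $q$ be the size of the residue field of $K$. The Frobenius $\varphi$ acts trivially on $\Lambda^+/\Lambda$. Its eigenvalues on $\Lambda$ are Frobenius eigenvalues of $\Jac\overline Y$, so they are Weil numbers of absolute value $\sqrt q$. Therefore every $\omega\in\Lambda^+$ can be written uniquely as
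$$\omega=\omega_*+\omega_1,$$
where $\omega_*$ is defined over $K$ and $\omega_1\in\Lambda\otimes\QQ$.

\begin{lem}\label{l:bertini}
There is an $\omega\in\Lambda^+$ with unit residues such that $\overline\omega$ has only simple zeros, and $\omega_1$ vanishes neither on $D$ nor at any zero of $\omega_*$.
\end{lem}
\begin{proof}
The space $\Lambda^+/p$ is an $\FF_p$-form of a base point free linear system of degree $2g-1$ on $\overline X$. Since $p>2g$, it contains a section with nonzero residue and a second section having no zero in common with the first. Their ratio is a separable map with at most $6g-4$ branch points. Since $p$ is large, some $\FF_p$-linear combination has simple zeros and nonzero residue. Let $\omega$ be a lift of it.

By Lemma \ref{l:raynaud} (2), evaluation at a point of $D$, or at a zero of $\omega_*$, is nonzero on $\Lambda$. We obtain the last condition by adding a general element of $p\Lambda$ to $\omega$.
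\end{proof}

Fix such an $\omega$. For $t$ in a small open neighbourhood of $1$ in $\ZZ_p$, the form $\omega(t)=\omega_*+t\omega_1$ lies in $\omega+p\Lambda$. Each zero $z$ of $\omega$ deforms analytically to a zero $z(t)\in Y(\bK)$ of $\omega(t)$. For two distinct zeros $z$ and $z'$ we put
$$I_{z,z'}(t)=\int_{z}^{z(t)}\omega(t)-\int_{z'}^{z'(t)}\omega(t)\in p\,\cO_{\bK}.$$
Each integral is taken inside a residue disc.

\begin{lem}\label{l:transcendence}
Let $S\subseteq\bK$ be a finite dimensional $\QQ_p$-subspace. Then the set of $t$ with $I_{z,z'}(t)\in S$ is closed and has empty interior.
\end{lem}
\begin{proof}
Write $I=I_{z,z'}$. The set is closed because $S$ is. Suppose that $t_0$ is an interior point. Then all derivatives of $I$ at $t_0$ lie in $S$. Since $\omega(t)$ vanishes at $z(t)$ and $z'(t)$, differentiating twice gives
\begin{equation}\label{e:second}
I''(t)\,dt=z(t)^*\omega_1-z'(t)^*\omega_1.
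\end{equation}

Let $\cZ$ be the $K$-variety of triples $(\eta,a,a')$, where $\eta\in\omega_*+H^0(Y,\Omega)_\chi$ and $a,a'$ are simple zeros of $\eta$. It is \'etale over this affine space, so the Euler vector field centred at $\omega_*$ lifts to a vector field $\mathcal E$ on $\cZ$. Consider the regular function
$$\Psi=\Res_a\frac{(\eta-\omega_*)^2}{\eta}-\Res_{a'}\frac{(\eta-\omega_*)^2}{\eta}.$$
Along the curve $P(t)=(\omega(t),z(t),z'(t))$, the field $\mathcal E$ is $t\,d/dt$, and (\ref{e:second}) gives $\Psi(P(t))=-t^2I''(t)$. Thus $(\mathcal E^i\Psi)(P(t_0))\in S$ for all $i\geq0$.

Next we construct a derivation. Let $R_d\subseteq\bK$ be the $K$-span of the monomials of degree $d$ in the coordinates of elements of $\Lambda$, taken in a $K$-basis of $H^0(Y,\Omega)_\chi$. The eigenvalues of $\varphi$ on $R_d$ have absolute value $q^{d/2}$, so the sum $R=\sum R_d$ is direct. Multiplication by $d$ on $R_d$ is therefore a $K$-derivation $\partial$ of $R$. It extends to an algebraic closure $\mathcal F$ of the fraction field of $R$. The point $P(t_0)$ is an $\mathcal F$-point of $\cZ$, and for every regular function $G$ on $\cZ$ we have
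$$\partial\bigl(G(P(t_0))\bigr)=(\mathcal EG)(P(t_0)).$$
Indeed, both sides are derivations in $G$, they agree on the affine coordinates, and $\cZ$ is \'etale over the affine space.

Since $S$ is finite dimensional, $(Q(\mathcal E)\Psi)(P(t_0))=0$ for some nonzero polynomial $Q$ over $\QQ_p$. Applying the powers of $\partial$, we see that all derivatives of $(Q(\mathcal E)\Psi)(P(t))$ vanish at $t_0$. So the algebraic function $\Psi(P(t))$ is killed by $Q(t\,d/dt)$. Its Puiseux expansion at $t=0$ then has only finitely many terms. It follows that the differential (\ref{e:second}) is pulled back from the rational curve with coordinate $t^{1/N}$, for some $N$. It is also holomorphic, because $\omega_1$ is. Hence it is zero.

Let $Z$ be the smooth complete curve with maps $p_1,p_2:Z\to Y$ given by $z(t)$ and $z'(t)$. These maps are nonconstant, since $\omega_*$ and $\omega_1$ have no common zero. We have shown that $p_1^*\omega_1=p_2^*\omega_1$. The function $-\omega_*/\omega_1$ pulls back to $t$ under both maps, so also $p_1^*\omega_*=p_2^*\omega_*$. Take a point of $Z$ that $p_1$ sends to $a\in D$. Then $p_2$ sends it to some $a'\in D$, and the ratio of the residues of $\omega_*$ at $a$ and $a'$ is a positive rational number. This ratio is also a value of the faithful character $\chi$, so $a=a'$. But $\omega_*/\omega_1$ has a simple pole at $a$, so it is injective near $a$. Hence $p_1=p_2$, contradicting $z\neq z'$.
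\end{proof}

\subsection{Admissible classes}

We now come to the main result of this section. Put $E_n=\QQ(\zeta+\zeta^{-1})$, where $\zeta$ has order $p^n$. This is a totally real field with a single prime above $p$.

\begin{prop}\label{p:admissible}
There are $\xi_0\in\Xi^\sigma$ and $c\geq1$ such that every $\xi\in\xi_0+p^c\,\Xi^\sigma$ has unit residues and satisfies the following. Let $n>c$, and let $K_n$ be the extension of $K$ generated by $E_n$ and the field of definition of $\xi\bmod p^n$. Then $C_n(\xi)$ has a form over $K_n$ for which $A_n(\xi)$ is rigid with respect to $E_n$.
\end{prop}

We call the elements of $\xi_0+p^c\,\Xi^\sigma$ \emph{admissible}.

\begin{proof}
Let $\omega$ be as in Lemma \ref{l:bertini}. Take for $M$ the extension of $\bK(\mu_{p^\infty})$ cut out by the cohomology $H^1$ of $Y\setminus D$ relative to the zeros of $\omega$, with coefficients in $\ZZ_p(1)$. It is a $p$-adic Lie extension. The group $G_M$ acts trivially on $\Xi$, and $\theta_\xi(z,z')=0$ for all $\xi$ and all zeros $z,z'$ of $\omega$.

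The map
$$p\,\cO_{\bK}\to\Hom\bigl(G_{\bK(\mu_{p^\infty})},\ZZ_p(1)\bigr),\qquad a\mapsto\Kum(\exp a),$$
is $\ZZ_p$-linear and injective. The characters that vanish on $G_M$ factor through a compact $p$-adic Lie group, so they form a finitely generated module. The corresponding elements $a$ therefore span a finite dimensional subspace $S\subseteq\bK$.

By Lemma \ref{l:transcendence} we can choose $t$ such that $I_{z,z'}(t)\notin S$ for all $z\neq z'$. Let $\xi_0\in\Xi^\sigma$ be the class with differential $\omega(t)$. By (\ref{e:kummer}),
$$\theta_{\xi_0}(z(t),z'(t))=\Kum\bigl(\exp I_{z,z'}(t)\bigr)\neq0.$$
Choose $c$ so that all these characters are nonzero modulo $p^c$.

Let $\xi$ be admissible. Then $\omega_\xi\equiv\omega(t)$ modulo $p^c$, so Lemma \ref{l:tails} applies. The zeros of $\omega_\xi$ are congruent to the $z(t)$ modulo $p^c$. Since $z(t)$ is a critical point of $h_{\xi_0}$, this displacement changes $h_{\xi_0}$ by a factor congruent to $1$ modulo $p^{2c}$. Such a factor is a $p^c$-th power. So for $n>c$ the characters $\kappa_z$ of Lemma \ref{l:tails} are pairwise distinct, for any form of the cover.

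The element $\sigma$ fixes $K_n$ and inverts $\zeta$, so $[K_n(\zeta):K_n]=2$. Let $I'$ be the inertia group of $K_n(\zeta)$. Choose a form of $C_n(\xi)$ over $K_n$, which exists since $Y\setminus D$ has $K$-points. The group $I'$ acts on $\overline A_z$ commuting with $\QQ(\zeta)$, hence through a character $\psi_z:I'\to\mu_{2p^n}$. The $\psi_z$ are distinct, since $\psi_z=\pm\kappa_z$ on $G_M$ and the $\kappa_z$ have odd order.

We next twist the form so that $\psi_z^a\neq\psi_{z'}$ for all $z,z'$ and all $a\neq1$ in $(\ZZ/2p^n)^\times$. Twisting by $\beta\in K_n^\times$ multiplies every $\psi_z$ by the Kummer character of $\beta$. The map $K_n^\times/p\to\Hom(I',\mu_p)$ has kernel of order at most $p$, so its image has at least $p^{[K_n:\QQ_p]}$ elements. Each of our conditions thus excludes a proportion at most $p^{-[K_n:\QQ_p]}$ of the classes $\beta$. There are fewer than $(2gp)^2p^n$ conditions, and $[K_n:\QQ_p]\geq\frac12(p-1)p^{n-1}$. As $p$ is large, a suitable $\beta$ exists.

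For this form, $I'$ acts on $V_\ell(A_n(\xi))\otimes\overline\QQ_\ell$ through distinct characters, for every $\ell\neq p$. So its commutant in $\End(\overline{A_n(\xi)})\otimes\QQ$ is $\prod_z\QQ(\zeta)$. The Weil group of $K_n$ permutes the factors and acts trivially on $E_n$. The element $\sigma$ lies in the inertia group, so it preserves each factor, and it acts on each by complex conjugation. Hence $\End_W(\overline{A_n(\xi)})=E_n^r$, where $r$ is the number of orbits of the Weil group on the zeros. Finally, $\prod_z\ZZ[\zeta]$ preserves $T_\ell$ for $\ell\neq p$, by Lemma \ref{l:tails}.
\end{proof}

\section{Motivic Sections are Geometric}\label{s:main}

In this section we prove Theorem \ref{t:main}. One direction is Example \ref{e:point}, so let $s$ be a motivic Selmer section of $X$.

\subsection{Reduction to a single place}

By Lemma \ref{l:support} we may replace $k$ by a finite extension, and we may replace $X$ by a neighbourhood of $s$. A hyperelliptic curve has no group of automorphisms isomorphic to $(\ZZ/3)^2$. Passing to the maximal abelian cover of exponent three, we may thus assume that $X$ is not hyperelliptic. Then $g\geq3$, and no cover of $X$ is hyperelliptic.

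After extending $k$, we choose a neighbourhood $X_2\to X$ of degree two, with involution $\iota$ and Jacobian $J_2$. We extend $k$ further so that $J_2$ is isogenous to a product of absolutely simple abelian varieties $P$, and all endomorphisms of $J_2$ are defined over $k$. We also require the $\ell$-torsion of each $P$ to be rational, for a fixed prime $\ell>2\dim J_2$.

Let $\mathcal V$ be the set of places $v$ of $k$ with $k_v=\QQ_p$, at which $X$ and $X_2$ have good reduction, and with $p$ sufficiently large. It has density one. For $v\in\mathcal V$, each $P$ has positive $p$-rank. Indeed, its Frobenius trace is congruent to $2\dim P$ modulo $\ell$, so it is nonzero. It is also smaller than $p$ in absolute value, so it is prime to $p$.

\begin{prop}\label{p:one_place}
Let $v\in\mathcal V$, and let $y_2\in X_2(k_v)$ be the local point of $s$. Then $y_2$ is algebraic over $k$, and a nonzero multiple of $y_2-\iota y_2$ lies in $J_2(k)$.
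\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main}, assuming Proposition \ref{p:one_place}]
The image of the map $X_2\to J_2$, $y\mapsto y-\iota y$, is a curve. The differences of its points generate the Prym variety, which has dimension $g-1\geq2$. So it is not a translate of an elliptic curve. By the Mordell--Lang theorem \cite{McQ}, it has only finitely many points in the division group of the finitely generated group $J_2(k)$. Hence the local points of $s$ at the places of $\mathcal V$ lie in one finite subscheme. We conclude by Lemma \ref{l:support}.
\end{proof}

The rest of this section is devoted to the proof of Proposition \ref{p:one_place}.

\subsection{The local point is algebraic}

Fix $v\in\mathcal V$ and an embedding $e:\overline k\to\overline\QQ_p$ above it. Let $\cL_2$ be the line bundle defining $X_2$, and choose $\cL$ as in Lemma \ref{l:raynaud}. Let $k_1$ be the field generated by the $(p-1)$-torsion of $\Jac X$. Its completion $K$ at $e$ is unramified over $\QQ_p$.

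Over $k_1$, the bundle $\cL$ determines a neighbourhood $Y\to X$ of $s$. It is Galois with group $\Gamma$, and it factors through $X_2$. Let $y\in Y(K)$ be the local point, and put $D=\Gamma y$. The cover $Y_K$ has a rational point and is geometrically the lift of an \'etale cover of the special fibre, so it has good reduction. We are thus in the situation of Section \ref{s:covers}.

Through $e$, the group $\Xi$ is identified with $H^1(\Delta',\ZZ_p(1))$, where $\Delta'$ is as in Lemma \ref{l:forms}. So $\Pi_s$ gives an action of $G_{k_1}$ on $\Xi$ extending the local one. We write it as $\xi\mapsto\tau\xi$. It is the usual action on $T_p(\Jac Y)$, and it is trivial on residues.

We fix an admissible class $\xi$ whose norm to $X_2$ has nonzero residue at $y_2$. Such a class exists because $\Xi^\sigma$ surjects onto the group of residues.

Let $n>c$. Let $F$ be the extension of $k_1$ generated by $E_n$ and the field of definition of $\xi\bmod p^n$ for this action. Its completion at $e$ is $K_n$. Choose a form of $\xi\bmod p^n$ over $F$, by Lemma \ref{l:forms}. The Prym part of the resulting module is a motivic virtual abelian variety $T^{(n)}$ with an action of $E_n$. Its local model at $e$ is a form of $A_n(\xi)$. By Proposition \ref{p:admissible} and weak approximation, we can choose the global form so that this local model is rigid. Proposition \ref{p:rigid} then shows that $A_n(\xi)$ is defined over a number field.

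\begin{lem}\label{l:algebraic}
The point $y$ is algebraic over $k$.
\end{lem}
\begin{proof}
We use the computation of Atiyah and Kodaira \cite{Ati}. Suppose that $y$ is transcendental. Then the covers $C_i(\xi)$, for $i\leq n$, are the generic fibres of smooth families over a complete curve $Y'$ which is finite over $Y_{\overline k}$. These families are cyclic covers of $Y'\times Y$, totally ramified along a union $\mathcal D$ of disjoint sections.

Let $\mathcal K$ be the relative canonical class of $Y'\times Y$ over $Y'$. We have $\mathcal K^2=0$ and $\mathcal D^2=-\mathcal K\cdot\mathcal D<0$. For the cover of degree $N$, the square of the relative canonical class is
$$N\bigl(\mathcal K+(1-1/N)\mathcal D\bigr)^2=(N-1/N)\,\mathcal K\cdot\mathcal D.$$
This is twelve times the degree of the Hodge bundle, and it increases strictly with $N$. So the family of Prym varieties $A_n(\xi)$ has a Hodge bundle of positive degree. It is therefore not isotrivial, contradicting the fact that its generic fibre is defined over $\overline k$.
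\end{proof}

\subsection{Comparing two Galois actions}

The curve $Y\setminus D$ is now defined over $k_1(y)$. This gives a second action of $G_{k_1(y)}$ on $\Xi$, which we write as $\xi\mapsto\tau*\xi$. The two actions agree on $T_p(\Jac Y)$, on residues, and on the decomposition group at $e$.

Let $k_2$ be the smallest extension of $k_1(y)$ over which $\xi\bmod p^c$ is invariant under both actions. Note that $\sigma\in G_{k_2}$. Choose a form of $\xi\bmod p^c$ over $k_2$ for each action. We obtain two representations of $G_{k_2}$ on $V_p(\Jac C_c(\xi))$. Let $H\subseteq G_{k_2}$ be the kernel of their sum. It acts trivially on $T_p(\Jac Y)$, so the formulas
$$\kappa(\tau)=\tau\xi-\xi,\qquad\kappa_*(\tau)=\tau*\xi-\xi$$
define $G_{k_2}$-equivariant homomorphisms $H\to T_p(\Jac Y)$.

\begin{lem}\label{l:torelli}
If $\tau\in H$ and $\kappa(\tau)\in p^c\,T_p(\Jac Y)^\sigma$, then $\kappa_*(\tau)=\kappa(\tau)$.
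\end{lem}
\begin{proof}
The class $\xi'=\tau\xi$ is admissible, and it is congruent to $\xi$ modulo $p^c$. Choose a lift $\tilde\tau\in\Pi_s$ of $\tau$ in the open subgroup defined by our form of $\xi\bmod p^c$. For each $n$, conjugation by $\tilde\tau$ maps the Tate module of $\Jac C_n(\xi)$ to that of $\Jac C_n(\xi')$. The Galois conjugate of the curve $C_n(\xi)$ by $\tau$ is $C_n(\tau*\xi)$. We thus get isometries
$$\Theta_n=\tilde\tau\circ\tau^{-1}:T_p(\Jac C_n(\tau*\xi))\to T_p(\Jac C_n(\xi')),$$
compatible with the maps between the levels. Since $\tau\in H$, the map $\Theta_c$ is the identity.

Let $n>c$, and consider $T^{(n)}$ over $F$ as above. At the embedding $e\circ\tau$ it has a local model which is a form of $A_n(\xi')$, the Tate modules being identified by $\tilde\tau$. Both $\xi$ and $\xi'$ are admissible. By weak approximation we can choose the global form so that the local models at $e$ and at $e\circ\tau$ are both rigid. (If the two embeddings induce the same place of $F$, the two conditions coincide.) Proposition \ref{p:rigid} gives $B$ and $\alpha$, and isomorphisms of polarized abelian varieties
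$$B_{\overline k}\to A_n(\xi),\qquad{}^\tau B_{\overline k}\to A_n(\xi').$$
They induce $\alpha$ and $\tilde\tau\alpha\tau^{-1}$ on $p$-adic Tate modules. They are defined over $\overline k$ because their sources and targets are. Conjugating the first by $\tau$ and comparing it with the second, we see that on the Prym part $\Theta_n$ comes from an isomorphism $A_n(\tau*\xi)\to A_n(\xi')$ of polarized abelian varieties.

The Jacobian of $C_n$ is isogenous to $\Jac C_c\times\prod_{c<i\leq n}A_i$, by an isogeny of $p$-power degree. The identity of $\Jac C_c$ and the isomorphisms just constructed therefore define a quasi-isogeny
$$\mu:\Jac C_n(\tau*\xi)\to\Jac C_n(\xi').$$
It preserves the polarizations and is an isomorphism on $\ell$-adic Tate modules for $\ell\neq p$. On $p$-adic Tate modules it is $\Theta_n$. So $\mu$ is an isomorphism of principally polarized abelian varieties, and it commutes with the projections to $\Jac Y$.

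By Torelli's theorem, $\pm\mu$ comes from an isomorphism of curves $C_n(\tau*\xi)\to C_n(\xi')$. The two resulting maps from $C_n(\tau*\xi)$ to $Y$ induce equal or opposite maps on Jacobians. The second case would make $Y$ hyperelliptic. In the first case the two maps differ by a translation of $\Jac Y$ preserving $Y$, so they are equal. The two covers of $Y$ are thus isomorphic, which means that $\tau*\xi\equiv a\,\xi'$ modulo $p^n$ for some unit $a$. Comparing residues gives $a\equiv1$. This holds for all $n$, so $\tau*\xi=\xi'$.
\end{proof}

\subsection{Kummer theory}

We finish with an argument in the style of Bashmakov and Ribet. The following vanishing argument is due to Serre \cite{Se2}.

\begin{lem}\label{l:injective}
The restriction map $H^1(k_2,V_pJ_2)\to\Hom(H,V_pJ_2)$ is injective.
\end{lem}
\begin{proof}
Let $\mathfrak g$ be the Lie algebra of the $p$-adic Lie group $G_{k_2}/H$. By Lazard's theorem, the kernel $H^1(G_{k_2}/H,V_pJ_2)$ embeds in the $G_{k_2}$-invariants of $H^1(\mathfrak g,V_pJ_2)$. The representation defining $H$ is pure of weight one, by Lemma \ref{l:virtual}. So a Frobenius element at a good place acts on $\mathfrak g$ with eigenvalues of absolute value $1$. It acts on $V_pJ_2$ with eigenvalues of absolute value different from $1$. Hence it has no invariants on any subquotient of $\Hom(\mathfrak g,V_pJ_2)$.
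\end{proof}

\begin{proof}[Proof of Proposition \ref{p:one_place}]
By Lemma \ref{l:algebraic}, the point $Q=y_2-\iota y_2$ lies in $J_2(k_2)$. Let $N$ be the $\QQ_p$-span of the image of $(\kappa,\kappa_*)$. A $\sigma$-invariant element of $N$ has a nonzero multiple to which Lemma \ref{l:torelli} applies. Since $\sigma$ acts with finite order, the span of $(\kappa-\kappa_*)(H)$ has no nonzero $\sigma$-invariants.

The analogue of $\Xi$ for the curve $X_2$, punctured at $y_2$ and $\iota y_2$, is an extension of $\ZZ_p$ by $T_pJ_2$. For the action given by $\Pi_s$, this extension is defined over $k$, and we let $[s]\in H^1(k,V_pJ_2)$ be its class. For the second action, its class is the Kummer class $[Q]\in H^1(k_2,V_pJ_2)$. By our choice of $\xi$, the norm of $\kappa-\kappa_*$ from $Y$ to $X_2$ is a nonzero multiple of $([s]-[Q])|_H$. So the image of $([s]-[Q])|_H$ spans a subrepresentation of $V_pJ_2$ with no nonzero $\sigma$-invariants.

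By Faltings, $V_pJ_2$ is a semisimple representation of $G_{k_2}$, with commutant $\End(J_2)\otimes\QQ_p$. Let $\epsilon$ be the central idempotent that projects onto the isotypic components having nonzero $\sigma$-invariants. By Lemma \ref{l:injective},
$$\epsilon[Q]=\epsilon[s]\quad\text{in }H^1(k_2,V_pJ_2).$$
Each simple factor $P$ of $J_2$ has positive $p$-rank. So $V_pP$ has a nonzero unramified quotient at $e$, and $\epsilon$ is nonzero on $V_pP$.

Both $\epsilon$ and $[s]$ are defined over $k$. Over a Galois extension $k_3/k$ containing $k_2$, we therefore have $\epsilon[\tau Q-Q]=0$ for every $\tau\in G_k$. The space $P(k_3)\otimes\QQ_p$ embeds in $H^1(k_3,V_pP)$, and a non-torsion point generates in it a free module over $\End(P)\otimes\QQ_p$. Hence $\tau Q-Q$ has torsion image in every $P$, so it is torsion. Thus a nonzero multiple of $Q$ is fixed by $G_k$.
\end{proof}

\section{Rational Points}\label{s:rational}

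In this section we deduce the conditional statements of the introduction.

\begin{proof}[Proof of Theorem \ref{t:FM}]
Suppose first that $X$ is projective and that $s$ is Selmer. By Lemma \ref{l:virtual}, every constituent of $T(\Pi')\otimes\overline\QQ_\ell$ satisfies the hypotheses of Conjecture \ref{c:FM}. So $s$ is motivic, and it comes from a rational point by Theorem \ref{t:main}.

Now let $X$ be any hyperbolic curve and let $s$ be Selmer. The neighbourhoods of $s$ of genus at least two are cofinal. On the compactification of each of them, $s$ induces a Selmer section, so each compactification has a rational point. These sets of rational points are finite by \cite{Fal}, so their inverse limit is nonempty. The image of $s$ then lies in the decomposition group of a rational point of the compactification of $X$. This proves (1).

For projective $X$, every adelic point surviving all finite descent obstructions is the adelic point of a Selmer section \cite[Theorem 11]{HaSt}. So it is rational by (1). By Harpaz and Schlank \cite{HaSc}, the adelic points surviving the homotopy obstruction form the \'etale Brauer set, and this set is contained in the finite descent set. This proves (2).

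The $p$-adic section conjecture \cite[Theorem 1.1]{OAI} states that every section of a smooth projective curve of genus at least two over a finite extension of $\QQ_p$ comes from a point. The same statement over $\mathbb R$ is known \cite{Moc}. So, for any section $s$ of $X$, the sections induced on the compactified neighbourhoods of genus at least two are Selmer. The argument for (1) now proves (3).
\end{proof}

\end{document}
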